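# Bounded body order suffices: complete invariants of point clouds and the one-percent problem for linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite configuration in $\mathbb R^d$ is determined up to congruence by the histogram of its $k$-point subconfigurations, where $k$ depends only on $d$. The same holds for every group of affine transformations. Hence rotation-invariant density correlations of one fixed body order are complete for atomic environments of any size, which answers a question of Pozdnyakov, Willatt, Bartók, Ortner, Csányi and Ceriotti. The main step is a solution of the "1% problem" of Becker and Breuillard on convolution operators on linear groups, over every field and with polynomial bounds.

## 1. Introduction

Bachmayr, Dusson, Ortner and Thomas [1] approximate functions of a multiset $X=[x_1,\dots,x_N]$ by products of the pooled features $A_v(X)=\sum_i\phi_v(x_i)$ of the atomic cluster expansion. The number of factors is the *correlation order*; the body order is one more. They leave open the coupling of permutation symmetry with groups such as $O(d)$ and $O(1,d)$.

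Without such a group, the features of order one already determine $X$. Averaging over rotations loses information, and no approximation scheme can recover what its features have lost. Pozdnyakov et al. [2] therefore asked whether some fixed finite order determines all higher correlations, and hence the configuration; see also [3]. They noted that the analogy with general signals suggests a negative answer. We show that the answer is positive.

A *configuration* is a finite multiset $X=[x_1,\dots,x_N]$ in $\mathbb R^d\times\Sigma$, where $\Sigma$ is any set of species. Let $G$ be a group of invertible affine maps, acting on the first factor. For a $j$-tuple $z$ of points put
$$n_X(z)=\#\{(i_1,\dots,i_j)\in\{1,\dots,N\}^j:\ (x_{i_1},\dots,x_{i_j})\in Gz\}.$$
The *$k$-deck* of $X$ is the collection of these numbers for $1\le j\le k$.

**Theorem 1.** *For every $d$ there is an integer $k(d)$ such that, for every group $G$ of invertible affine maps of $\mathbb R^d$, any two configurations with the same $k(d)$-deck are $G$-equivalent.*

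There is no genericity assumption and no restriction on the number of points. The theorem covers the orthogonal, Euclidean, Lorentz and Poincaré groups.

Now take one species and $G=O(d)$ or $SO(d)$. An *invariant of order $\le k$ and degree $\le D$* is a function
$$X\mapsto\sum_{j\le k}\ \sum_{i_1,\dots,i_j}p_j(x_{i_1},\dots,x_{i_j}),$$
where the $p_j$ are $G$-invariant polynomials of total degree at most $D$. It is a linear combination of products of at most $k$ pooled features.

**Corollary 2.** *For every $N\ge1$ there are $2dN+1$ invariants $\Phi_i$, of order $\le k(d)$ and degree $O_d(N^2)$, that separate all inequivalent configurations of at most $N$ points. Every continuous $G$-invariant function of such configurations in a closed ball about the origin equals $F(\Phi_1,\dots,\Phi_{2dN+1})$ for some continuous $F$.*

**Previous results.**

- Generic configurations are determined by their pairwise distances (Boutin–Kemper [4]).
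- For rigid motions of the plane, Pebody, Radcliffe and Scott [5] proved that order 18 suffices. Finite cyclic and abelian groups were treated by Grünbaum–Moore [6] and Pebody [7].
- For isometries in dimension $d\ge3$, no bound independent of $N$ was known, to my knowledge. Counting arguments going back to Alon, Caro, Krasikov and Roditty [8] give order $O_d(\log N)$.
- For $O(3)$, order 3 is insufficient [2], and so is order 7 (Domina–Ceriotti [9]).
- Hordan, Derksen, Petrache and Dym [10] proved that degree $O(dN^2)$ separates when the order is unrestricted, and that degree $N^2/4-1$ is necessary for $d\ge2$. So Corollary 2 attains the optimal growth of the degree at bounded order.

The proof rests on a theorem of independent interest. Let $\lambda$ denote the left regular representation of a discrete group $\Gamma$ on $\ell^2(\Gamma)$.

**Theorem 3.** *For every $n$ there is $C$ with the following property. Let $K$ be any field, $\Gamma\le GL_n(K)$, and $\mu$ a countably supported probability measure on $\Gamma$ with $\|\lambda(\mu)\|\ge\varepsilon>0$. Then*
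$$\mu(gA)\ge(\varepsilon/2)^C$$
*for some $g\in\Gamma$ and some amenable subgroup $A\le\Gamma$. In characteristic zero, $A$ can be taken triangularizable over $\overline K$.*

Becker and Breuillard [11] treated norms close to 1. They posed as the "1% problem" whether any lower bound $\delta_n(\varepsilon)>0$ holds in general. Breuillard and Jacobé de Naurois [12] recently proved this property for free and fully residually free groups. A power of $\varepsilon$ is the best possible form of bound: the uniform measure on $r$ free generators has norm at least $r^{-1/2}$ and gives mass at most $2/r$ to each amenable coset.

Our $k(d)$ is very large, and we do not determine its optimal value.

**Outline.** Sections 3 and 4 prove Theorem 3 using all absolute values of a global field at once. Section 5 deduces that every configuration contains an *anchor*: a subset of bounded size whose copies in the configuration are all related by a virtually abelian group. Sections 6 and 7 finish by Fourier analysis on that group.

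## 2. Preliminaries

Constants $c,C,C_i>0$ depend only on the matrix size $n$.

For a global field $K$, fix absolute values $|\cdot|_v$ and weights $w_v>0$ satisfying the product formula $\sum_vw_v\log|x|_v=0$ for $x\neq 0$. For number fields, $|\cdot|_v$ extends a standard absolute value of $\mathbb Q$ and $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The archimedean weights then sum to 1.

We use three known results.

**(F1) Height gap** (Breuillard [13]; another proof is in [14]). Let $K$ be a number field and $F\subset SL_n(K)$ a finite symmetric set generating a group that is not virtually solvable. Then $\sum_vw_v\log R_v(F)\ge c$, where $R_v$ is the joint spectral radius at $v$.

**(F2) Mal'cev–Platonov** (see [15, Chapters 3 and 10]). There is $J=J(n)$ such that every virtually solvable subgroup of $GL_n(\mathbb C)$ has a triangularizable subgroup of index at most $J$.

By complete reducibility, a subgroup of $O(n)$ that is triangularizable over $\mathbb C$ is abelian.

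**(F3) Spaces of norms** [16, 17]. For archimedean $v$, consider the norms on $\mathbb C^n$ of the form $q(\sum x_ie_i)=(\sum r_i^2|x_i|^2)^{1/2}$, for some basis $(e_i)$ and $r_i>0$. For other $v$, consider the norms on $K_v^n$ of the form $\max_i r_i|x_i|_v$. Let $\mathcal N_v$ consist of those with $\prod r_i=|\det(e_1,\dots,e_n)|_v$. This condition does not depend on the diagonalizing basis.

Any $p,q\in\mathcal N_v$ have a common diagonalizing basis, and
$$\operatorname{dist}_v(p,q)=\Big(\sum_i\log^2\frac{p(e_i)}{q(e_i)}\Big)^{1/2}$$
makes $\mathcal N_v$ a proper CAT(0) space: the symmetric space or the Bruhat–Tits building. In particular, $p$ and $q$ have a midpoint $o$ such that, for all $y$,
$$\operatorname{dist}_v(o,y)^2\le\tfrac12\operatorname{dist}_v(p,y)^2+\tfrac12\operatorname{dist}_v(q,y)^2-\tfrac14\operatorname{dist}_v(p,q)^2.\tag{1}$$

For $0<\alpha\le1$, call a finite set $S\subset\Gamma$ *$\alpha$-coherent* if there are nonnegative unit vectors $f,f'\in\ell^2(\Gamma)$ with $\langle\lambda(g)f,f'\rangle\ge\alpha$ for all $g\in S$. Every probability measure on such a set has operator norm at least $\alpha$.

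**Lemma 4.** (a) *If $\|\lambda(\mu)\|\ge\varepsilon$, then some $(\varepsilon/4)$-coherent set $S\subset\operatorname{supp}\mu$ has $\mu(S)\ge\varepsilon/2$.*

(b) *If $S$ is $\alpha$-coherent, $S\subset\Lambda\le\Gamma$, and $\varphi:\Lambda\to\Gamma'$ is a homomorphism, then $\varphi(S)$ is $\alpha$-coherent in $\Gamma'$.*

*Proof.* (a) Choose nonnegative unit vectors with $\langle\lambda(\mu)f,f'\rangle\ge3\varepsilon/4$. Let $S$ consist of the $g\in\operatorname{supp}\mu$ with $\langle\lambda(g)f,f'\rangle\ge\varepsilon/4$. It is finite because matrix coefficients of $\lambda$ vanish at infinity, and $3\varepsilon/4\le\mu(S)+\varepsilon/4$.

(b) Write $\Gamma=\bigsqcup_\gamma\Lambda\gamma$. Put $\bar f(y)^2=\sum_\gamma\sum_{x\in\varphi^{-1}(y)}f(x\gamma)^2$, define $\bar f'$ likewise, and apply Cauchy–Schwarz. ∎

## 3. Coherent sets in general position are small

Let $n\ge2$ and $m=m(n)=n^2\max\{J,2n+2\}$. A subset of $GL_n(K)$ is in *general position* if each of its subsets of size at most $n^2$ is linearly independent in $M_n(K)$.

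In positive characteristic, let $\mathbb F$ be the algebraic closure of the prime field. Call a set $B$ *constant* if, for every $g\in\langle B^{-1}B\rangle$, all ratios of eigenvalues of $g$ lie in $\mathbb F$. In characteristic zero no set is called constant.

**Proposition 5.** *If $S\subset GL_n(K)$ is $\alpha$-coherent, is in general position, and has no constant $m$-subset, then $|S|\le(2/\alpha)^C$.*

The proof occupies this section. We may assume $|S|\ge m$.

### 3.1. Reduction to a global field

Let $\mathcal R\subset\overline K$ be the algebra over $\mathbb Q$, or over $\mathbb F$, generated by the entries of $S\cup S^{-1}$ and the inverses of the determinants expressing general position. In characteristic zero, reduce modulo a maximal ideal. This gives a number field.

In positive characteristic, choose for each $m$-subset an element witnessing that it is not constant. Adjoin its eigenvalues and their inverses to $\mathcal R$. The witnessing ratios are finitely many nonconstant functions on the irreducible variety $\operatorname{Spec}\mathcal R$. Choose two closed points at which each of these functions takes different values, and restrict to an irreducible curve through both [18, §6]. The ratios remain nonconstant, and our finitely many generators now lie in a global field.

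By Lemma 4(b), all hypotheses survive. After a finite extension, we may therefore assume that $K$ is a global field and $S\subset K^\times SL_n(K)$. Put $\Gamma=GL_n(K)$.

### 3.2. Scales

The group $\Gamma$ acts isometrically on $\mathcal N_v$ by $(gq)(u)=|\det g|_v^{1/n}q(g^{-1}u)$. Scalars act trivially. Put
$$\rho_v(p,q)=\log\sup_{u\ne0}\frac{p(u)}{q(u)}.$$
This function is $\Gamma$-invariant and satisfies the triangle inequality, but it is not symmetric. The logarithms in (F3) sum to zero, so
$$0\le\rho_v\le\operatorname{dist}_v\le n\rho_v.$$
If $\det g=1$, then $\rho_v(p,gq)=\log\|g\|_{q\to p}$.

Let $Z$ be the set of families $(q_v)\in\prod_v\mathcal N_v$ with $q_v$ the standard norm for almost all $v$. On $Z$ put $\operatorname{dist}=\sum w_v\operatorname{dist}_v$ and $\rho=\sum w_v\rho_v$.

A finite set $B\subset\Gamma$ is *$t$-controlled by $(p,q)\in Z^2$* if $\operatorname{dist}(p,bq)\le t$ for all $b\in B$. Its *scale* $t(B)$ is the infimum of such $t$ over all $(p,q)$. The scale is monotone in $B$, and $t(B^{-1})=t(B)$.

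**Lemma 6.** *Every $m$-subset $B\subset S$ has $t(B)>0$. If $K$ is a number field, then $t(B)\ge c$.*

*Proof.* Rescale the elements of $B$ to have determinant 1, and put $F=B^{-1}B$. If $B$ is $t$-controlled by $(p,q)$, then $\operatorname{dist}(q,gq)\le2t$ for $g\in F$.

Let $K$ be a number field. If $\langle F\rangle$ were virtually solvable, (F2) would put $n^2$ elements of $B$ in one coset of a triangularizable group. They would be linearly dependent. Hence (F1) applies and gives
$$c\le\sum_vw_v\log R_v(F)\le\sum_{g\in F}\rho(q,gq)\le2m^2t.$$

Let $K$ be a function field. Since $B$ is not constant, some word $g$ in $F$, of length $\ell$ say, has spectral radius $r>1$ at some place $v$. Then $w_v\log r\le\operatorname{dist}(q,gq)\le2\ell t$. ∎

**Lemma 7.** *Let an $m$-subset $B\subset S$ be $t$-controlled by $(p,q)$. Then for all $y,z\in Z$,*
$$\max_{b\in B}\rho(y,bz)\ge\rho(y,p)+\tfrac12\rho(q,z)-C_1t.$$

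*Proof.* Rescale so that $\det b=1$. Fix $v$ and omit it from the names of the norms. Let $\Delta$ be the standard determinant of $n^2$ vectors in $M_n$. Hadamard's inequality, in bases diagonalizing $p$ and $q$, gives
$$|\Delta(E_1,\dots,E_{n^2})|_v\le\kappa_v\prod_i\|E_i\|_{q\to p}.\tag{2}$$
The change of bases contributes nothing, by the normalization in (F3). We take $\kappa_v=n^{n^2}$ for archimedean $v$ and $\kappa_v=1$ otherwise.

For an $n^2$-subset $I\subset B$ put
$$e_v(I)=\sum_{b\in I}\rho_v(p,bq)-\log|\Delta(I)|_v+2\log\kappa_v.$$
This is nonnegative by (2). Let $e_v=\sum_Ie_v(I)$. The product formula gives $\sum_vw_ve_v\le Ct$, where for number fields Lemma 6 absorbs the terms $\log\kappa_v$.

In a basis diagonalizing $q$ and $z$, choose a basis vector $u$ with $q(u)/z(u)=e^{\rho_v(q,z)}$. Choose $u'$ with $y(u')/p(u')=e^{\rho_v(y,p)}$. Let $E$ send $u$ to $u'$ and the other basis vectors to zero. Then
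$$\|E\|_{z\to y}=e^{\rho_v(y,p)+\rho_v(q,z)}\|E\|_{q\to p}.$$
Expand $E$ in the basis $I$ by Cramer's rule. Bound the coefficients using (2) and $\|b\|_{q\to p}\ge1$. The triangle inequality, which is ultrametric at nonarchimedean places, shows that some $b\in I$ satisfies
$$\rho_v(y,bz)\ge\rho_v(y,p)+\rho_v(q,z)-e_v.\tag{3}$$
Since $I$ was arbitrary, (3) fails for fewer than $n^2$ elements of $B$. Those elements still satisfy
$$\rho_v(y,bz)\ge\rho_v(y,p)-n\rho_v(q,z)-\operatorname{dist}_v(p,bq)$$
by the triangle inequality. As $(n+1)n^2/m\le1/2$, we obtain
$$\frac1m\sum_{b}\rho_v(y,bz)\ge\rho_v(y,p)+\tfrac12\rho_v(q,z)-e_v-\frac1m\sum_b\operatorname{dist}_v(p,bq).$$
Multiply by $w_v$ and sum over $v$. ∎

Put $C_2=2n(C_1+1)$. For a finite set $D$, write $\lambda(D)=|D|^{-1}\sum_{g\in D}\lambda(g)$. Part (b) of the next lemma is in the spirit of the "ping-pong with overlaps" of [11].

**Lemma 8.** *Let $D\subset S$, with $|D|\ge m$, be $t$-controlled by $(p,q)$.*

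(a) *If $D$ is also $t$-controlled by $(p',q')$, then $\operatorname{dist}(p,p')+\operatorname{dist}(q,q')\le C_2t$.*

(b) *If $a\in\Gamma$ and $\operatorname{dist}(q,aq)>C_2t$, then $\|\lambda(D)\lambda(a)\lambda(D)^*\|\le2\sqrt{m/|D|}$.*

*Proof.* For (a), apply Lemma 7 with $y=p'$ and $z=q'$.

For (b), fix $o\in Z$. For $z$ with $\operatorname{dist}(q,z)>C_2t$, put
$$U_z=\{x\in\Gamma:\rho(xo,z)\le\rho(xo,q)\}.$$
If $x\in bU_z$ with $b\in D$, then $\rho(xo,bz)\le\rho(xo,bq)\le\rho(xo,p)+t$. By Lemma 7 this holds for fewer than $m$ elements $b$. So the sets $bU_z$ overlap with multiplicity less than $m$, and Cauchy–Schwarz gives
$$\|\lambda(D)1_{U_z}\|\le\sqrt{m/|D|},$$
where $1_U$ denotes a multiplication operator.

Put $U^\pm=U_{a^{\pm1}q}$. If $x\notin U^-$, then $\rho(axo,q)>\rho(axo,aq)$, so $ax\in U^+$. Therefore
$$\lambda(a)=\lambda(a)1_{U^-}+1_{U^+}\lambda(a)(1-1_{U^-}),$$
and (b) follows. ∎

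The next lemma is an averaged version, for products of different sets, of the square-root growth of displacement used in [13].

**Lemma 9.** *Let $B_1,\dots,B_L\subset\Gamma$ have $s$ elements each, and let $b_j\in B_j$ be independent and uniform. For every $q\in Z$,*
$$\sum_{j=1}^Lt(B_j)\le12s^{5/2}\sqrt L\ \mathbb E\operatorname{dist}(q,b_1\cdots b_Lq).$$

*Proof.* Fix $v$ and put $r=\mathbb E\operatorname{dist}_v(q_v,b_1\cdots b_Lq_v)$. We find $o_0,\dots,o_L\in\mathcal N_v$ with
$$\sum_j\sum_{b\in B_j}\operatorname{dist}_v(o_{j-1},bo_j)\le12s^{5/2}\sqrt L\,r.\tag{4}$$
If $r=0$, take $o_j=b_{j+1}\cdots b_Lq_v$, which is independent of the choices. For almost all $v$ this case occurs and gives the standard norm. Summing (4) over $v$ with weights $w_v$ therefore proves the lemma.

Suppose $r>0$. Put $\psi(x)=\sqrt{r^2+x^2}$ and
$$F_j(p)=\mathbb E\,\psi\big(\operatorname{dist}_v(p,b_{j+1}\cdots b_Lq_v)\big).$$
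Let $o_j$ minimize $F_j$, with minimum $M_j$. Since $F_{j-1}(p)=\mathbb E F_j(b_j^{-1}p)$, we have
$$r=M_L\le\dots\le M_0\le2r,\qquad F_j(b^{-1}o_{j-1})\le2sr\quad(b\in B_j).$$

We need a uniform convexity estimate. Let $p,p'$ have distance $\delta$ and midpoint $o$. For a point $y$, let $a,a',a''$ be the values of $\psi(\operatorname{dist}_v(\cdot,y))$ at $p,p',o$, and put $A=(a+a')/2$. Since $(\psi')^2=1-r^2/\psi^2$, the mean value theorem gives $(a-a')^2\le\delta^2(1-r^2/(4A^2))$. By (1),
$$a''^2\le A^2+\frac{(a-a')^2-\delta^2}{4}\le A^2-\frac{\delta^2r^2}{16A^2},\qquad\text{so}\qquad a''\le A-\frac{\delta^2r^2}{32A^3}.$$
Average over $y=b_{j+1}\cdots b_Lq_v$ and use the convexity of $A^{-3}$. With $\bar A=(F_j(p)+F_j(p'))/2$, this gives
$$M_j\le F_j(o)\le\bar A-\frac{\delta^2r^2}{32\bar A^3}.$$
Take $p=b^{-1}o_{j-1}$ and $p'=o_j$. Then $\bar A\le2sr$, so
$$\operatorname{dist}_v(o_{j-1},bo_j)^2\le128s^3r\,\big(F_j(b^{-1}o_{j-1})-M_j\big).$$
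The sum of the right side over $b$ and $j$ telescopes to $128s^4r(M_0-M_L)\le128s^4r^2$. Cauchy–Schwarz gives (4). ∎

### 3.3. Proof of Proposition 5

Put $s=m+1$, and fix an even integer $L$ with $\sqrt L>24s^{5/2}C_2(C_2+2)$. Put $R=\lceil2/\alpha^2\rceil$ and $\delta=\frac12(\alpha^2/2)^L$. Choose an integer $M\le(2/\alpha)^C$ such that
$$2\sqrt{m/M}\le\delta,\qquad L(s^2+1)/M<\delta^{s^L}.\tag{5}$$
We show that $|S|\ge RM^2$ is impossible.

**Step 1: choice of a scale.** Choose disjoint $M$-subsets $D_1,\dots,D_{RM}$ of $S$ successively, each of least scale among the $M$-subsets of what remains. Group them, in order, into sets $T_1,\dots,T_R$ of $M$ blocks each.

Let $f,f'$ witness coherence and put $u_i=\lambda(T_i)^*f'$. Then $\|u_i\|\le1$ and $\langle u_i,f\rangle\ge\alpha$, so $\|\sum u_i\|^2\ge\alpha^2R^2$. Hence $\langle u_i,u_j\rangle\ge\alpha^2/2$ for some $i<j$. Put $T=T_j$. By averaging, there is a block $D\subset T_i$ such that $u=\lambda(D)^*f'$ satisfies $\langle u,u_j\rangle\ge\alpha^2/2$. In particular $\|\lambda(T)u\|\ge\alpha^2/2$.

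Put $t=t(D)$, which is positive by Lemma 6. By the greedy choice,
$$\text{every $M$-subset of $T$ has scale at least $t$.}\tag{6}$$
Fix $(p,q)$ by which $D$ is $2t$-controlled.

**Step 2: many long words move $q$ little.** Since $\|u\|\le1$, the spectral theorem and Hölder's inequality give
$$\langle(\lambda(T)^*\lambda(T))^{L/2}u,u\rangle\ge(\alpha^2/2)^L=2\delta.$$
Let $a=g_1^{-1}g_2\cdots g_{L-1}^{-1}g_L$, with the $g_l$ independent and uniform in $T$. The last inequality implies $\mathbb E\|\lambda(D)\lambda(a)\lambda(D)^*\|\ge2\delta$. By Lemma 8(b) and (5), with probability at least $\delta$,
$$\operatorname{dist}(q,aq)\le2C_2t.\tag{7}$$

Now sample $s$ independent elements of $T$ for each of the $L$ positions. Apply Jensen's inequality once in each position. With probability at least $\delta^{s^L}$, all $s^L$ resulting words satisfy (7).

**Step 3: few samples have small scale.** Put $\tau=t/(C_2+2)$. Fix an $m$-subset $B\subset T$, and let $Q$ be the set of $g\in T$ with $t(B\cup\{g\})<\tau$. For each $g\in Q$, choose a pair by which $B\cup\{g\}$ is $\tau$-controlled. Lemma 8(a), applied to $B$, shows that $Q$ is $(C_2+1)\tau$-controlled by any one of these pairs. Since $(C_2+1)\tau<t$, (6) gives $|Q|<M$.

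As $|T|=M^2$, a random $s$-tuple has a repeated entry or scale less than $\tau$ with probability at most $(s^2+1)/M$.

By (5), we can therefore choose $L$ sets of $s$ elements, each of scale at least $\tau$, such that all the resulting words satisfy (7). Invert the sets in odd positions and apply Lemma 9:
$$\frac{Lt}{C_2+2}\le12s^{5/2}\sqrt L\cdot2C_2t.$$
This contradicts the choice of $L$. ∎

## 4. Proof of Theorem 3

We may assume that $n\ge2$ and $K$ is algebraically closed. Take $S$ from Lemma 4(a), and put $\beta=(\varepsilon/4)^{2n^2}$.

Let $m_*=\max_{2\le r\le n}m(r)$. Choose an integer $N\le(2/\varepsilon)^C$ exceeding both $m_*$ and the bounds of Proposition 5 for $(\beta/4)$-coherent sets in dimensions $2,\dots,n$. Put
$$\kappa=\frac{\beta}{4N^{m_*}},\qquad\eta_0=\frac{\beta}{8n^4N^{n^2}},\qquad\eta=\eta_0\kappa^n.$$
All three are at least $(\varepsilon/2)^C$.

Let $\iota(g)=(g,g^{-1})\in M_n(K)^2$. Choose a linear subspace $W\subset M_n(K)^2$ maximizing $\mu(S\cap\iota^{-1}W)\,\eta^{\dim W}$, and put $S_0=S\cap\iota^{-1}W$. Then
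$$\mu(S_0)\ge\eta^{2n^2}\varepsilon/2.\tag{8}$$
Let $\nu$ be $\mu$ conditioned on $S_0$. Call a probability measure on $S_0$ *$\theta$-diffuse* if it gives mass at most $\theta$ to $\iota^{-1}W'$ for every proper subspace $W'\subset W$. By maximality, $\nu$ is $\eta$-diffuse. In particular $\iota(S_0)$ spans $W$.

Put $\Lambda=\langle S_0^{-1}S_0\rangle$, so that $S_0$ lies in a left coset of $\Lambda$. The spans of the sets $(S_0^{-1}S_0)^j$ increase strictly until they stabilize. Hence $\operatorname{span}\Lambda$ is spanned by the words
$$g_1^{-1}g_2\cdots g_{2n^2-1}^{-1}g_{2n^2},\qquad g_i\in S_0.\tag{9}$$

**Claim.** *Let $\pi$ be a composition factor of the $\Lambda$-module $K^n$ of dimension $r\ge2$, and let $\nu'$ be $\eta_0$-diffuse. Then $K$ has positive characteristic, and $\nu'$ gives mass at least $\kappa$ to a left coset of a subgroup $\Lambda_\pi\le\Lambda$ with $\pi(\Lambda_\pi)$ amenable.*

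*Proof.* Let $\sigma$ be the law of the word (9) when its letters are independent with law $\nu'$. Then $\|\lambda(\sigma)\|=\|\lambda(\nu')\|^{2n^2}\ge\beta$.

By Burnside's theorem, $\pi(\Lambda)$ spans $M_r(K)$. So a nonzero linear functional on $M_r(K)$, evaluated on the image of (9), defines a nonzero multilinear form on $W^{2n^2}$. Exposing one variable at a time shows that this form vanishes with probability at most $2n^2\eta_0$.

By Lemma 4(a), some $(\beta/4)$-coherent subset of $\operatorname{supp}\sigma$ has mass at least $\beta/2$. Let $\sigma'$ be $\sigma$ conditioned on it. Then $\pi_*\sigma'$ gives each hyperplane mass at most $4n^2\eta_0/\beta$.

Sample $a_1,\dots,a_N$ independently from $\sigma'$. With probability at least $1-4n^4N^{n^2}\eta_0/\beta=1/2$, the $\pi(a_i)$ are distinct and in general position. In that event, Lemma 4(b) and Proposition 5 show that they contain a constant $m$-subset, where $m=m(r)$. So the characteristic is positive.

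By symmetry and averaging, we can fix $a_1,\dots,a_{m-1}$ so that, with probability at least $1/(2N^m)$ over $a_m$, the matrices $\pi(a_1),\dots,\pi(a_m)$ form a constant $m$-set in general position. Let $e_i$ be a scalar multiple of $\pi(a_1^{-1}a_i)$ with determinant 1. The matrices $e_1,\dots,e_{r^2}$ form a basis of $M_r(K)$. Their $\mathbb F$-span $\mathcal B$ does not depend on $a_m$.

For each such $a_m$, all elements of $\langle e_1,\dots,e_m\rangle$ have eigenvalues, and hence traces, in $\mathbb F$. The trace form is nondegenerate, so this group lies in $\mathcal B$. In particular $\mathcal B$ is a finite-dimensional $\mathbb F$-algebra, and $\mathcal B^\times$ is locally finite.

Put $\Lambda_\pi=\{x\in\Lambda:\pi(x)\in K^\times\mathcal B^\times\}$. Its image under $\pi$ is amenable, and $\sigma(a_1\Lambda_\pi)\ge\kappa$. Fixing suitably all letters of (9) but the last gives a left coset of $\Lambda_\pi$ with $\nu'$-mass at least $\kappa$. ∎

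In characteristic zero, the Claim shows that all composition factors have dimension one. So $\Lambda$ is triangularizable, and (8) proves the theorem.

In positive characteristic, start from $\nu$ and apply the Claim to each composition factor of dimension at least two in turn, conditioning each time on the coset obtained. There are at most $n$ steps, so all the measures are $\eta_0$-diffuse. We obtain a left coset of $A=\Lambda\cap\bigcap_\pi\Lambda_\pi$ with $\nu$-mass at least $\kappa^n$. The group $A$ has amenable image in every composition factor, and the common kernel is unipotent. Hence $A$ is amenable, and (8) finishes the proof. ∎

## 5. Anchors

In this section, polynomials are real polynomials in the matrix entries.

**Lemma 10.** *Let $\Gamma\le O(n)$ be an infinite group with no nontrivial abelian normal subgroup, and let $X\subset\Gamma$ be finite and nonempty. There are a subset $A\subset X$ with $|A|\le C$ and a polynomial of degree at most $C$ that vanishes on $\{h\in\Gamma:hA\subset X\}$ but not on all of $\Gamma$.*

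*Proof.* Call a subset of $\Gamma$ *rich* if every polynomial of degree at most 2 vanishing on it vanishes on $\Gamma$. Put $\omega(g)=|X\cap g^{-1}X|/|X|$.

If $\{\omega>0\}$ is not rich, any singleton $A$ works. Otherwise let $\alpha>0$ be the largest value of $\omega$ for which $\{\omega\ge\alpha\}$ is rich. Then $\{\omega>\alpha\}$ is not rich. By linear algebra, there is a rich set $\{g_1,\dots,g_s\}\subset\{\omega\ge\alpha\}$ with $s\le C$. Define
$$\phi_i(h)=\mathbb P(hx\in X\text{ and }hg_ix\in X),\qquad x\text{ uniform in }X\cap g_i^{-1}X,$$
and put $\phi=\min_i\phi_i$. We claim that, for an integer $C_3$,
$$|\{h\in\Gamma:\phi(h)\ge\beta\}|\le\Big(\frac2{\alpha\beta}\Big)^{C_3}\qquad(0<\beta\le1).\tag{10}$$

Let $P$ be this finite set, and suppose it is nonempty. Put $\delta=(\alpha\beta^2/2)^C$, with $C$ from Theorem 3. Choose a subspace $W\subset M_n(\mathbb R)$ maximizing $|P\cap W|(\delta/3)^{\dim W}$, and put $P'=P\cap W$. Then $|P'|\ge(\delta/3)^{n^2}|P|$, and each proper subspace of $W$ contains at most a fraction $\delta/3$ of $P'$. It suffices to prove $|P'|=1$.

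Fix $g=g_i$, and let $h,h'$ be independent and uniform in $P'$. By Cauchy–Schwarz,
$$\begin{aligned}\mathbb E\,|hgh'^{-1}X\cap X|&=\sum_{x\in\Gamma}\mathbb P(h'x\in X)\,\mathbb P(hgx\in X)\\&\ge\sum_{x\in X\cap g^{-1}X}\mathbb P(hx\in X,\ hgx\in X)^2\ \ge\ \alpha\beta^2|X|.\end{aligned}$$
So the law of $hgh'^{-1}$ has operator norm at least $\alpha\beta^2$. By Theorem 3, it gives mass at least $\delta$ to a coset $\gamma T$ with $T$ abelian. Let $\mathcal A$ be the commutative algebra spanned by $T$.

The bilinear map
$$W\times W\to M_n(\mathbb R)/\gamma\mathcal A,\qquad(h,h')\mapsto hgh'^{\mathsf T},$$
vanishes on at least a fraction $\delta$ of $P'\times P'$. A nonzero bilinear map vanishes on at most a fraction $2\delta/3$. Hence $\xi(h,h'):=hgh'^{-1}$ lies in $\gamma\mathcal A$ for all $h,h'\in P'$.

Take any $h,h'\in P'$ and put $u=h^{-1}h'$. Both
$$\xi(h,h')^{-1}\xi(h,h)=huh^{-1}\qquad\text{and}\qquad\xi(h,h)^{-1}\xi(h',h)=h(g^{-1}ug)h^{-1}$$
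lie in $\mathcal A$. So $u$ commutes with $g^{\mathsf T}ug$ for $g=g_1,\dots,g_s$. This condition is quadratic in $g$, so by richness it holds for all $g\in\Gamma$. The conjugates of $u$ thus generate an abelian normal subgroup, and $u=1$. This proves (10).

Put $k=3C_3+1$. Dyadic summation of (10) gives
$$\sum_h\phi(h)^k\le\sum_{j\ge0}2^{-jk}(2^{j+2}/\alpha)^{C_3}\le2(4/\alpha)^{C_3}.$$
Form $A$ from $k$ uniform points of $X$ and, for each $i$, $k$ pairs $\{x,g_ix\}$ with $x$ uniform in $X\cap g_i^{-1}X$. Make all choices independently. Then
$$\mathbb P(hA\subset X)\le\omega(h)^k\phi(h)^k.$$

If $\alpha<1/2$, the expected number of $h$ with $hA\subset X$ and $\omega(h)\le\alpha$ is at most $2\cdot4^{C_3}\alpha^{2C_3+1}<1$. So for some $A$, every $h$ with $hA\subset X$ lies in $\{\omega>\alpha\}$, which is not rich.

If $\alpha\ge1/2$, then for some $A$ at most $2\cdot8^{C_3}$ elements $h$ satisfy $hA\subset X$. Since $\Gamma$ is infinite, a product of that many affine functions vanishes on them but not on all of $\Gamma$. ∎

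**Proposition 11.** *Let $X$ be a finite spanning subset of $\mathbb R^n$. There are a spanning subset $A\subset X$ with $|A|\le C$ and a group $H\le GL_n(\mathbb R)$, having an abelian subgroup of index at most $J(n)$, such that*
$$B(A):=\{g\in GL_n(\mathbb R):gA\subset X\}\subset H.$$

*Proof.* Let $\mathcal E$ be the unique origin-centred ellipsoid of least volume containing $X$. By John's theorem [19], it is already the least such ellipsoid for a subset of at most $n(n+1)/2$ points. Form $A_0$ from this subset and $n$ points of $X$ whose determinant has the least nonzero absolute value.

If $gA_0\subset X$, then $|\det g|\ge1$ and $A_0\subset g^{-1}\mathcal E$. By uniqueness, $g^{-1}\mathcal E=\mathcal E$. After a change of coordinates, $B(A_0)$ is therefore a finite subset of $O(n)$.

Let $C_4\ge1$ bound the constants of Lemma 10 in all dimensions up to $n^2$. Let $I(A)$ be the space of polynomials of degree at most $2C_4$ vanishing on $B(A)$. Start with $A=A_0$. Whenever some $F\subset B(A)$ with $|F|\le C_4$ satisfies $I(A\cup FA)\ne I(A)$, replace $A$ by $A\cup FA$, which is still a subset of $X$. Each step increases $\dim I(A)$. The process therefore stops with $|A|\le C$ and
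$$I(A\cup FA)=I(A)\qquad\text{for all }F\subset B(A)\text{ with }|F|\le C_4.\tag{11}$$

Let $H\le O(n)$ be the closure of $\langle B(A)\rangle$. If $P\in I(A)$ and $b\in B(A)$, then $g\mapsto P(gb)$ vanishes on $B(A\cup bA)$, so it lies in $I(A)$. Thus the finite-dimensional space $I(A)$ is invariant under right translation by $B(A)$, and hence by $H$. Since $1\in B(A)$, every polynomial in $I(A)$ vanishes on $H$.

Suppose the Lie algebra $\mathfrak h$ of $H$ is not abelian. Then $\mathfrak s=[\mathfrak h,\mathfrak h]$ is nonzero and semisimple. Let $\pi:H\to O(\mathfrak s)$ be the adjoint action. Its entries are quadratic polynomials, and $\Gamma=\pi(H)$ is an infinite compact group with Lie algebra $\operatorname{ad}\mathfrak s$.

An abelian normal subgroup of $\Gamma$ is finite, because $\mathfrak s$ has no nonzero abelian ideal. It therefore centralizes the identity component. But an automorphism of $\mathfrak s$ commuting with all of $\operatorname{ad}\mathfrak s$ is trivial. So Lemma 10 applies to $\pi(B(A))\subset\Gamma$.

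Lift the subset it provides to $F\subset B(A)$ with $|F|\le C_4$, and let $Q$ be the polynomial it provides. If $g\in B(A\cup FA)$, then $g\in H$ and $gF\subset B(A)$, so $Q(\pi(g))=0$. By (11), $Q\circ\pi\in I(A)$. Hence $Q$ vanishes on $\Gamma$, a contradiction.

So the compact group $H$ is virtually abelian. By (F2) and the remark after it, $H$ has an abelian subgroup of index at most $J$. ∎

## 6. Reconstruction in virtually abelian groups

A *family* on a group $H$ is a finite collection $F=(F_i)$ of finitely supported functions $H\to\mathbb Q$. Its *translates* are the families $(F_i(h_0\,\cdot))$. Its *correlations of order $\ell\ge1$* are the numbers
$$\sum_{h\in H}\prod_{j=1}^\ell F_{i_j}(hh_j).$$

**Lemma 12.** *Suppose $H$ has an abelian subgroup $T$ of index at most $J$, and every finite subgroup of $T$ is generated by $r$ elements. Then two families $F,F'$ with the same correlations of order at most $18J(r+1)$ are translates.*

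The Galois argument in Step 1 goes back to [6, 7]. The multiplication of correlations in Step 3 is the idea of Kocay's lemma in graph reconstruction.

*Proof.* **Step 1: if $H$ is finite abelian with $r\ge1$ generators, order $9r$ suffices.** Write the dual group additively. The correlations of order $\ell$ determine the products $\prod_j\widehat F_{i_j}(\chi_j)$ with $\chi_1+\dots+\chi_\ell=0$.

Let $\Xi$ be the set of $\chi$ for which the vector $\widehat F(\chi)$ is nonzero. Order two shows that $\widehat F'$ vanishes off $\Xi$, and that $\widehat F'(\chi)=\theta(\chi)\widehat F(\chi)$ on $\Xi$, with $|\theta|=1$ and $\theta(-\chi)=\theta(\chi)^{-1}$. For $\chi_j\in\Xi$ and $\ell\le9r$,
$$\chi_1+\dots+\chi_\ell=0\quad\Longrightarrow\quad\prod_j\theta(\chi_j)=1.\tag{12}$$

Since $F$ is rational, Galois conjugation shows that $\Xi$ contains, with $\chi$, every generator of $\langle\chi\rangle$. By the Chinese remainder theorem, every element of a finite cyclic group is a sum of at most three generators. Using such sums, extend $\theta$ to $\Xi'=\bigcup_{\chi\in\Xi}\langle\chi\rangle$. By (12) the extension is well defined and satisfies (12) on $\Xi'$ for $\ell\le3r$. In particular it is a character on each $\langle\chi\rangle$.

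For a prime $p$, let $M_p$ be generated by the elements of $\Xi'$ of $p$-power order. It is an abelian $p$-group of rank at most $r$, so $r$ of those elements generate it. Since $\Xi'$ is closed under multiples, every element of $M_p$ is a sum of $r$ elements of $\Xi'\cap M_p$. By (12) with $\ell\le3r$, these sums extend $\theta$ to a character of $M_p$.

These characters combine to a character of $\bigoplus_pM_p=\langle\Xi\rangle$. It agrees with $\theta$ on each $\langle\chi\rangle$, because it does so on the primary components. Extend it to the whole dual group. It is then evaluation at an element of $H$, so $F'$ is a translate of $F$.

**Step 2: if $H=T$, order $9(r+1)$ suffices.** By order two, we may assume both families are nonzero. Let $D$ be the union of all their supports, and replace $H$ by $\langle D\rangle$. This group is the product of some $\mathbb Z^s$ and a finite group with $r$ generators.

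A generic homomorphism $\mathbb Z^s\to\mathbb Z$, reduced modulo a large integer, gives a finite quotient of $H$ with $r+1$ generators into which $DD^{-1}D$ injects. The correlations of the pushed-forward families are sums of correlations of the original ones. By Step 1, the pushed-forward families are translates. Comparing supports, the translation is by the image of some $t\in DD^{-1}$. Now $F'$ and $F(t\,\cdot)$ are supported in $DD^{-1}D$ and have the same push-forward, so they are equal.

**Step 3: the general case.** Let $\gamma$ run over representatives of $H/T$, including 1, and $y$ over representatives of $T\backslash H$. Define families on $T$ by $F^\gamma_{i,y}(t)=F_i(\gamma ty)$, and likewise for $F'$.

If $P$ is a correlation on $T$, then $\sum_\gamma P(F^\gamma)$ is a correlation of $F$ of the same order. A product of correlations of orders $\ell$ and $\ell'$ is a sum of correlations of order $\ell+\ell'$, obtained by summing over the relative shift.

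Suppose $F'^1$ is not a translate of any $F^\gamma$. Step 2 gives correlations $P_\gamma$ of order at most $9(r+1)$ with $P_\gamma(F'^1)\ne P_\gamma(F^\gamma)$. Put
$$\Psi(\cdot)=\prod_\gamma\big(P_\gamma(\cdot)-P_\gamma(F^\gamma)\big)^2.$$
This is a constant plus a combination of correlations of order at most $18J(r+1)$. Therefore
$$0=\sum_\gamma\Psi(F^\gamma)=\sum_\gamma\Psi(F'^\gamma)\ge\Psi(F'^1)>0,$$
which is absurd. So $F'^1=F^\gamma(t\,\cdot)$ for some $\gamma$ and $t$, which means $F'=F(\gamma t\,\cdot)$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Identify $\mathbb R^d$ with $\mathbb R^d\times\{1\}\subset\mathbb R^{d+1}$, so that $G$ acts linearly. Let $a$ and $J$ bound the anchor size and the index in Proposition 11 in all dimensions up to $d+1$. Put
$$k(d)=18J(d+2)(a+1).$$

Let $X,Y$ have the same $k(d)$-deck. We may assume $X$ is nonempty. Let $U$ be the linear span of its positions. Apply Proposition 11 to the set of positions, obtaining $A$ and $H\le GL(U)$. Choose a tuple $z$ of at most $a$ points of $X$ whose positions are the elements of $A$.

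Since $n_Y(z)=n_X(z)>0$, we may move $Y$ by $G$ so that it contains $z$. For each $y\in Y$, the tuple $(z,y)$ is equivalent to a tuple in $X$, so its positions span a space of dimension at most $\dim U$. Hence the positions of $Y$ lie in $U$.

Let $G'$ consist of the restrictions to $U$ of the elements of $G$ that preserve $U$, and put $H'=H\cap G'$. If $g\in G$ carries $z$ into $X$, then $g$ preserves $U$ and $g|_U\in H'$.

The same holds if $g$ carries $z$ into $Y$. Indeed, $(z,gz)$ then occurs in $Y$, so some $g_1\in G$ carries it into $X$. Both $g_1$ and $g_1g$ preserve $U$ and restrict to elements of $H'$, and hence so does $g$.

Let $f_X$ be the multiplicity function of $X$, extended to tuples by taking products. A linear map of $U$ is determined by its effect on $z$. So for $h_1\in H'$ and any tuple $z'$ in $U\times\Sigma$,
$$n_X(h_1z,z')=\sum_{h\in H'}f_X(hh_1z)\,f_X(hz'),\tag{13}$$
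and the same formula holds for $Y$.

Define functions on $H'$ by
$$F_*(h)=f_X(hz),\qquad F_x(h)=f_X(hz)f_X(hx)\quad(x\in U\times\Sigma),$$
and define $F'$ from $Y$ in the same way. These functions are integer-valued and finitely supported, and only finitely many are nonzero. By (13), their correlations of order $\ell$ are entries of the $\ell(a+1)$-deck.

Finite abelian subgroups of $GL(U)$ are diagonalizable over $\mathbb C$, so they are generated by $d+1$ elements. Lemma 12 therefore gives $h_0\in H'$ with $F'=F(h_0\,\cdot)$. Evaluating at the identity gives $f_Y(z)=f_X(h_0z)>0$, and then $f_Y(x)=f_X(h_0x)$ for every $x\in U\times\Sigma$. Thus $X=h_0Y$, and $h_0$ is the restriction of an element of $G$. ∎

**Proof of Corollary 2.** Put $k=k(d)$. Let $X,Y$ be inequivalent configurations of at most $N$ points. Theorem 1 gives a tuple $z$ of length $j\le k$ with $n_X(z)\ne n_Y(z)$.

The inner products within $X$ and within $Y$ take at most $2N^2$ values. Lagrange interpolation in each Gram entry gives an $O(d)$-invariant polynomial, of degree at most $4k^2N^2$, that agrees with the indicator of $O(d)z$ on all $j$-tuples from $X$ or from $Y$. If $G=SO(d)$ and $z$ spans $\mathbb R^d$, multiply it by $(1+\Delta/\Delta(z))/2$, where $\Delta$ is a maximal minor that is nonzero at $z$. If $z$ does not span, its $O(d)$- and $SO(d)$-orbits coincide.

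Summing this polynomial over all $j$-tuples distinguishes $X$ from $Y$. So the finite-dimensional space of invariants of order $\le k$ and degree $\le4k^2N^2+d$ separates configurations of at most $N$ points.

We reduce their number by the standard generic projection argument (see [20]). Let $\Psi$ be the vector of a basis of this space. The cone
$$\{s(\Psi(X)-\Psi(Y)):\ s\in\mathbb R,\ |X|,|Y|\le N\}$$
is semialgebraic of dimension at most $2dN+1$. The kernel of a generic linear map to $\mathbb R^{2dN+1}$ therefore meets it only at zero. Composing $\Psi$ with such a map gives $\Phi=(\Phi_i)$.

The configurations of at most $N$ points in a closed ball, modulo $G$, form a compact space. On it $\Phi$ is continuous and injective, hence a homeomorphism onto its image. The Tietze extension theorem now gives $F$. ∎
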